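# A 2-approximation for minimum-cost k-connected spanning subgraphs, for every fixed k

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khuller and Raghavachari asked in 1995 whether the undirected minimum-cost $k$-node-connected spanning subgraph problem admits approximation ratio 2. This was known only for $k\le 3$, and the best ratio for general fixed $k$ was $4+\varepsilon$. We obtain ratio 2 for every fixed $k$. When $k$ is part of the input, we obtain ratio $2+O(k^8\log^3 n/\sqrt n)$ relative to the standard LP. Consequently, the integrality gap of that LP is $2\pm o(1)$ for $k\le n^{1/17}$.

## 1. Introduction

In **$k$-Connected Subgraph** we are given a simple undirected $k$-connected graph $G=(V,E)$ with $n$ nodes and edge costs $c\ge0$. We seek a $k$-connected spanning subgraph of minimum cost, denoted $\mathrm{opt}$. We assume $k\ge2$.

The standard relaxation, due to Frank and Jordán [12], minimizes $c\cdot x$ over
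$$
\mathrm{LP}(G)=\{x\in[0,1]^E:\ x(E(A,B))\ge k-|X|\ \text{ for all partitions }(A,X,B)\text{ of }V\text{ with }A,B\ne\emptyset\}.
$$
Here $E(A,B)$ is the set of edges between $A$ and $B$. This polytope contains the incidence vector of every $k$-connected spanning subgraph. Let $\tau\le \mathrm{opt}$ be the optimal value.

### Previous results

Khuller and Raghavachari [15] asked for ratio 2; see [3] for the history. The best known ratios are as follows.

| Range | Ratio | Source |
|---|---|---|
| $k=2,3$ | 2 | Khuller–Raghavachari [15]; Auletta et al. [2] |
| $k=4,5$ | 3 | Dinitz–Nutov [8] |
| $k=6,7$ | 4 | Kortsarz–Nutov [16] |
| $n\ge k^3$ | 6 | Cheriyan–Végh [6]; Fukunaga–Nutov–Ravi [13] |
| $n\ge 2^{\ell-1}k^{2\ell+1}$ | $4+2/\ell$ | Nutov [22] |
| all $n,k$ | $23-20/(n-k)$ | Belgi–Nutov, December 2026 [3] |

Even for raising the connectivity by one, the best general ratios are $17/3$, and 4 when $n$ is at least about $3k$; see [4].

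### New results

**Theorem 1.** For every fixed $k$, $k$-Connected Subgraph has a deterministic polynomial-time 2-approximation algorithm.

**Theorem 2.** There is a deterministic polynomial-time algorithm, with $k$ part of the input, that finds a $k$-connected spanning subgraph of cost at most
$$\Bigl(2+O\bigl(k^8\log^3 n/\sqrt n\bigr)\Bigr)\tau .$$
The implied constant is absolute. The integrality gap is at least $2-2/(n-k+1)$ for $n\ge k+2$, so the leading constant 2 is optimal.

Theorem 1 improves the best known ratio for every fixed $k\ge4$. A constant ratio below 2 for any fixed $k$ would give the same ratio for $k=2$, where none is known: add $k-2$ nodes joined to all nodes at zero cost.

The running time in Theorem 1 is $n^{g(k)}$ for a rapidly growing function $g$. Whether ratio 2 is achievable when $k$ is unrestricted remains open.

### Approach

Our first step resembles the *inflation* idea in Nutov's work on $k$-connected $m$-dominating sets [21]. Uncrossing fails for node cuts because a separator can swallow the terminals on one side of another cut. Nutov first makes a cheap purchase that puts too many terminals in every deficient set for this to happen. He then solves the well-behaved residual problem.

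We inflate the *root* instead. A single rooted computation costs at most $2\tau$, but it misses the cuts whose separator contains the root. Two separators together cannot swallow a $K_{2k-1}$ minor. So once we have bought such a minor, one rooted computation finishes the job (Section 2).

Two further arguments give the factor 2.

- If there is no cheap minor, there is a small node set with a much smaller neighborhood. Such a set contains a root that needs no inflation (Sections 3 and 4).
- For fixed $k$, we can guess enough edges of an optimal solution to pay for the minor (Section 5).

### Notation

We identify edge sets with spanning subgraphs. Logarithms have base 2. For a node set $U$, $N(U)$ is the set of its neighbors outside $U$. An edge is *at* $U$ if it has an end in $U$. Put
$$t=2k-1,\qquad \lambda=25k^3 .$$

A **separation** of a graph is an ordered partition $(A,X,B)$ of its nodes with no edge between $A$ and $B$. Parts may be empty. Its **separator** is $X$ and its **order** is $|X|$. It is **deficient** if $A,B\neq\emptyset$ and $|X|<k$. A graph on $V$ is $k$-connected exactly when it has no deficient separation.

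A **$K_h$-model** is a subgraph consisting of $h$ disjoint trees, its *branch sets*, and one edge between each two of them. A **model** means a $K_t$-model.

A **pocket** is a node set $U$ with $|U|>\lambda|N(U)|$.

## 2. One rooted computation

For ordered partitions $\sigma=(A,X,B)$ and $\sigma'=(A',X',B')$ of $V$, let $\sigma\wedge\sigma'$ have first part $A\cap A'$ and last part $B\cup B'$. Let $\sigma\vee\sigma'$ have first part $A\cup A'$ and last part $B\cap B'$. The sizes of their middle parts sum to $|X|+|X'|$.

We use the following theorem on positively intersecting supermodular functions.

**Frank's theorem** ([11]; see also [3, Section 3.1]). Let $f$ be a nonnegative integer function on such partitions, equal to zero when $A$ or $B$ is empty. Suppose that
$$f(\sigma)+f(\sigma')\le f(\sigma\wedge\sigma')+f(\sigma\vee\sigma')$$
whenever $f(\sigma),f(\sigma')>0$ and $A\cap A'\ne\emptyset$. Then for any digraph on $V$, the constraints $0\le z\le1$ and $z(\text{arcs from }A\text{ to }B)\ge f(A,X,B)$ define an integral polytope.

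**Lemma 1.** Let $G'$ be a $k$-connected spanning subgraph of $G$, and let $F\subseteq E(G')$. Suppose we are given either (a) a model contained in $F$, or (b) a node $v$. In polynomial time we can find $J\subseteq E(G')\setminus F$ with
$$c(J)\le 2\sum_{e\notin F}c_ex_e\qquad\text{for all }x\in \mathrm{LP}(G')$$
and with the following property.

- In case (a), $F\cup J$ is $k$-connected.
- In case (b), $v$ lies in the separator of every deficient separation of $F\cup J$. If also $F=\emptyset$, then $J$ has minimum degree at least $k$.

*Proof.* The *root sets* are the branch sets in case (a), and the single set $\{v\}$ in case (b). Call a deficient separation $(A,X,B)$ of $F$ *active* if $B$ contains a root set. Let $f=k-|X|$ on active separations, and $f=0$ on all other partitions.

Let $\sigma,\sigma'$ be active, with $A\cap A'\neq\emptyset$. We claim that $B\cap B'$ contains a root set. This is clear in case (b). In case (a), some branch set avoids $X\cup X'$, since $|X\cup X'|\le 2k-2$. It is connected, and it is equal or adjacent to a branch set in $B$, so it lies in $B$. Likewise it lies in $B'$.

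Both $\sigma\wedge\sigma'$ and $\sigma\vee\sigma'$ are separations of $F$. By the claim, each is active or has order at least $k$. So on each of them $f$ is at least $k$ minus the order, and Frank's theorem applies.

Replace each edge of $E(G')\setminus F$ by two opposite arcs of the same cost. Copying any $x\in\mathrm{LP}(G')$ to both arcs gives a point of Frank's polytope. Let $J$ be the set of edges underlying a minimum-cost vertex of that polytope. The cost bound follows.

This vertex can be found by the ellipsoid method. Indeed, for each node $u$ and root set $K$, the constraints with $u\in A$ and $K\subseteq B$ are separated by one minimum-cut computation. In it, the other nodes have capacity 1 and the edges of $F$ have infinite capacity.

The set $J$ has an edge across every active separation. In case (a), every deficient separation of $F$ is active after possibly exchanging $A$ and $B$, because its separator misses a branch set. In case (b), the same holds when $v\notin X$.

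Finally, if $F=\emptyset$, the degree bounds are the constraints for $(\{u\},\emptyset,V-u)$ with $u\ne v$, and for $(V-v,\emptyset,\{v\})$. ∎

Orienting separations toward a clique minor, as in case (a), is the tangle construction of Robertson and Seymour [24].

## 3. Every pocket contains a good root

Let $H$ be a graph with node set $W$ and a set $T\subseteq W$ of terminals. A **shift** of a separation $(A,X,B)$ is a separation $(A',X',B')$ with
$$|X'|\le|X|,\qquad A'\cap T\subseteq A,\qquad B'\cap T\subseteq B.$$
Thus each terminal stays in its part or moves into the separator. A shift of a shift is a shift.

A node $v\in W\setminus T$ is **essential** if some separation of order less than $k$ has $v$ in the separator of each of its shifts. We call that separation a *witness* for $v$.

**Gluing.** Let $H_1\subseteq H$ be a subgraph with its own terminal set $T_1$. Suppose $H_1$ contains every edge of $H$ at $V(H_1)\setminus T_1$. Take a separation of $H$ and replace its restriction to $H_1$ by a shift with respect to $T_1$. The result is a separation of $H$ of no larger order. Indeed, each end of an edge outside $H_1$ either stays in its part or moves into the separator.

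The next lemma adapts the cut-covering method of Kratsch and Wahlström [18]. Its splitting and rank reduction follow the treatment of edge cuts in [5, 19].

**Lemma 2.** There are at most $12k^2|T|$ essential nodes.

*Proof.* If $T=\emptyset$, then $(\emptyset,\emptyset,W)$ is a shift of every separation and no node is essential. Assume $T\neq\emptyset$.

**Step 1.** Suppose every separation of order less than $k$ has fewer than $3k$ terminals in $A$ or fewer than $3k$ terminals in $B$. We show that there are at most $4k^2|T|$ essential nodes.

Form a digraph by bidirecting $H$ and adding, for each $u\in W\setminus T$, a new sink $\hat u$ with an arc from every neighbor of $u$. Call a node set *linked* if it is the set of last nodes of a family of disjoint directed paths starting in $T$. Paths of length zero are allowed.

The linked sets are the independent sets of a matroid of rank $|T|$, called a gammoid. Gammoids are representable over every sufficiently large field (see [18]). So there are vectors $\varphi(\cdot)\in\mathbb R^{|T|}$ such that a set is linked exactly when its vectors are linearly independent.

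Fix an essential node $v$ and a witness $(A,X,B)$ of minimum order. By symmetry assume $|A\cap T|<3k$. Each shift of this witness is also a witness, so it has order exactly $|X|$.

*Claim.* There are $|X|+1$ disjoint paths from $T\setminus B$ to $X\cup\{\hat v\}$.

Suppose not. By Menger's theorem, a set $Y$ of at most $|X|$ nodes meets every path from $T\setminus B$ to $X\cup\{\hat v\}$. Let $A'$ be the set of nodes of $W$ reachable from $T\setminus B$ by paths avoiding $Y$. Put $X'=Y\cap W$ and $B'=W\setminus(A'\cup X')$.

No node of $X$ is reachable, so $A'\subseteq A$. Also $T\setminus B\subseteq A'\cup X'$. Hence $(A',X',B')$ is a shift. It follows that $v\in X'$ and $|X'|=|X|$, so $Y=X'$. Thus $\hat v\notin Y$. Since $\hat v$ is not reachable, $v$ has no neighbor in $A'$. Moving $v$ to $B'$ now gives a shift whose separator avoids $v$. This contradiction proves the claim.

Every node of $X$ ends one of the paths in the claim, so none of them enters $B$. Adding paths of length zero shows that $X\cup(T\cap B)\cup\{\hat v\}$ is linked.

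In contrast, let $u\in B\setminus T$. Every path from $T$ to $\hat u$ meets $X\cup(T\cap B)$, so $X\cup(T\cap B)\cup\{\hat u\}$ is not linked. Therefore the space
$$L_B=\operatorname{span}\varphi\bigl(X\cup(T\cap B)\bigr)$$
contains $\varphi(\hat u)$ for all $u\in B\setminus T$, but does not contain $\varphi(\hat v)$.

By the symmetric argument, $L_A=\operatorname{span}\varphi(X\cup(T\cap A))$ contains $\varphi(\hat u)$ for all $u\in A\setminus T$, but does not contain $\varphi(\hat v)$. The space $L_A+\mathbb R\varphi(\hat v)$ has dimension at most $4k$.

Choose a generic linear map $\pi:\mathbb R^{|T|}\to\mathbb R^{4k}$. It is injective on each of the finitely many spaces $L_A+\mathbb R\varphi(\hat v)$, one for each essential $v$. Choose also vectors $\psi(u)\in\mathbb R^k$ for $u\in W$, such that any set of at most $k$ of them is independent. For each essential $v$ there are linear functionals

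- $\alpha_v$, zero on $\psi(X-v)$ and nonzero on $\psi(v)$;
- $\beta_v$, zero on $\pi(L_A)$ and nonzero on $\pi\varphi(\hat v)$;
- $\gamma_v$, zero on $L_B$ and nonzero on $\varphi(\hat v)$.

Associate with each essential node $u$ the tensor $\psi(u)\otimes\pi\varphi(\hat u)\otimes\varphi(\hat u)$. The functional $\alpha_v\otimes\beta_v\otimes\gamma_v$ is nonzero on the tensor of $v$. It is zero on the tensor of every $u\neq v$, since $u$ lies in $X-v$, $A$ or $B$. So these tensors are linearly independent. They lie in a space of dimension $4k^2|T|$, which completes Step 1.

**Step 2.** Step 1 covers the case $|T|<3k$. For $|T|\ge3k$ we prove the bound $12k^2(|T|-2k)$ by induction on $|T|$. If Step 1 applies, its bound is at most this one.

Otherwise there is a separation $(A_1,Y,A_2)$ with $|Y|<k$ and $|A_i\cap T|\ge3k$ for $i=1,2$. Give $H_i=H[A_i\cup Y]$ the terminal set $T_i=(T\cap A_i)\cup Y$. Then
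$$3k\le|T_i|<|T|,\qquad |T_1|+|T_2|\le|T|+2k-2 .$$
By gluing, each essential node of $H$ outside $Y$ is essential in $H_1$ or in $H_2$. So the number of essential nodes is at most
$$k+12k^2(|T_1|+|T_2|-4k)\le12k^2(|T|-2k).\qquad∎$$

**Lemma 3.** Let $U$ be a pocket of a $k$-connected graph $G_0$ on $V$. There is a node $v\in U$ with the following property. Let $H$ be any graph on $V$ that has the same edges at $U$ as $G_0$. If $v$ lies in the separator of every deficient separation of $H$, then $H$ is $k$-connected.

*Proof.* Let $S=N(U)$. For each $s\in S$, mark $k$ of its neighbors in $U$, or all of them if it has fewer. Let $S^+$ be the set of nodes of $S$ with at least $k$ neighbors in $U$.

Let $H_1$ have node set $U\cup S^+$ and all edges of $G_0$ at $U$ within this set. Its terminals are the marked nodes and the nodes of $S^+$. Every edge at an unmarked node of $U$ lies in $H_1$.

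There are at most $k|S|$ marked nodes and at most $2k|S|$ terminals. By Lemma 2, at most $k|S|+24k^3|S|<|U|$ nodes are marked or essential in $H_1$. Choose $v\in U$ that is neither. This choice does not depend on $H$.

Suppose $H$ has a deficient separation $(A,X,B)$. Shift it within $H_1$ and glue. This gives a separation $(A',X',B')$ of $H$ with $|X'|<k$ and $v\notin X'$. We show that it is deficient, contradicting the hypothesis on $H$.

We have $A\not\subseteq U$, since otherwise $(A,X,B)$ would be a deficient separation of $G_0$. Take $a\in A\setminus U$. If $a\notin S^+$, then $a$ does not move, so $a\in A'$. If $a\in S^+$, it has $k$ marked neighbors. None of them is in $B$, so none is in $B'$. Since $|X'|<k$, one of them is in $A'$. Thus $A'\ne\emptyset$. Symmetrically, $B'\ne\emptyset$. ∎

## 4. A small model or a small pocket

In Sections 4 and 5, constants may depend on $k$. The *density* of a nonempty graph is its number of edges divided by its number of nodes. Put $D=64^t$.

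The next lemma is a form of a theorem of Kostochka and Pyber [17]; see also [10]. We include a proof.

**Lemma 4.** A graph with $N$ nodes and density $d\ge D$ contains a model with at most $3t^3\log N/\log d$ edges.

*Proof.* Put $\beta=d^{1/t}/8\ge d^{1/(2t)}$ and $\rho=1+\log_\beta N$. We show by induction on $h$ that every subgraph of density $\delta\ge(8\beta)^h$ has a $K_h$-model with at most $h^2\rho$ edges, in which each branch set contains an edge. The case $h=0$ is trivial.

For $h\ge1$, pass to a subgraph of minimum degree at least $\delta$. Let $L_0,L_1,\dots$ be its breadth-first layers, starting from the two ends $L_0$ of an edge. Put $B_j=L_0\cup\dots\cup L_j$.

Some $j\le\log_\beta N$ has $|B_{j+1}|\le\beta|B_j|$. Then $B_{j+1}$ induces density at least $\delta/(2\beta)$. After deleting $L_0$, the density is still at least $\delta/(2\beta)-2\ge\delta/(4\beta)$.

Group the remaining edges by the first layer that they meet. Each node occurs in at most two groups. So for some $1\le i\le\rho$, group $i$ has density at least $\delta/(8\beta)$. It lies within $L_i\cup L_{i+1}$, and each of its edges meets $L_i$.

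By induction this group contains a $K_{h-1}$-model, and each branch set meets $L_i$. Join each branch set to $L_0$ by a shortest path. These paths without their ends in $L_i$, together with the starting edge, contain a new branch set. At most $h\rho$ edges are added.

Finally, $t^2\rho\le3t^3\log N/\log d$, because $d\le N$. ∎

The next proof combines star contraction [7] with a standard count of neighborhoods in sparse graphs [14].

**Lemma 5.** There is a constant $C\ge6t^3$ with the following property. Let $G_0$ be a graph with $n\ge C$ nodes, and let $Z$ be a set of at most $n/C$ nodes. Then $G_0$ has a model with at most $C\log n$ edges, or a pocket $U$ disjoint from $Z$ with $|U\cup N(U)|\le C$.

*Proof.* Put $\Lambda=D+4^D$. Choose $\gamma>0$ with $3\gamma(1+\lambda D(\Lambda+1))\le1/2$, and put $\Delta=2D/\gamma$. Choose $j$ with $D(1-\frac1{4D})^j\le\gamma$. Define $s_0=1$, $s_{i+1}=s_i+\Delta s_i^2$ and $s=s_j$. We take $C$ sufficiently large in terms of these constants.

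A *shallow minor* is a simple graph obtained from $G_0$ by contracting disjoint connected subgraphs of radius at most $s$, and deleting nodes and edges.

Suppose some shallow minor has density at least $D$. By Lemma 4 it contains a model with $O(\log n)$ edges. Lift each of these edges to $G_0$, and join its ends to the centers of the contracted subgraphs. This gives a model in $G_0$ with at most $2s+1$ times as many edges, and we are done.

So assume every shallow minor has density less than $D$. Each shallow minor then has a node order in which every node has at most $2D$ earlier neighbors. This has two consequences:

- Its edges split into $2D$ forests, and hence into $4D$ star forests.
- If it has $N$ nodes, it has at most $4^DN+1$ cliques, counting the empty one.

**Breaking the graph into small components.** Delete $Z$ and all nodes of degree greater than $\Delta$. This deletes at most $2\gamma n$ nodes.

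Partition the rest into singleton clusters and repeat the following step $j$ times. Weight each edge of the cluster adjacency graph by the number of original edges that it represents. Choose a star forest carrying at least a $1/(4D)$ fraction of the weight, and merge each star into one cluster.

After $i$ steps, the clusters are connected and have at most $s_i$ nodes. So the cluster graph is always a shallow minor, and the required star forest exists. At the end, at most $\gamma n$ edges join different clusters. Delete one end of each.

Let $Y\supseteq Z$ be the set of all deleted nodes. Then $|Y|\le3\gamma n$. Every component $K$ of $G_0-Y$ has $|K|\le s$ and $|N(K)|\le\Delta s$.

**Counting neighborhoods.** Build a graph $\Gamma$ on $Y$, initially without edges, by processing the components in turn. If $N(K)$ contains two nodes not yet adjacent in $\Gamma$, join one such pair and call $K$ *used*.

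Contracting each used component into one end of its edge shows that $\Gamma$ is a shallow minor. So at most $D|Y|$ components are used. The neighborhood of each unused component is a clique of $\Gamma$. Hence the family $\mathcal S$ of distinct sets $N(K)$ has at most $\Lambda|Y|+1$ members.

Contract one component for each member of $\mathcal S$. Together with $Y$, this gives another shallow minor, so
$$\lambda\sum_{S\in\mathcal S}|S|\le\lambda D\bigl((\Lambda+1)|Y|+1\bigr)<n-|Y|.$$
Therefore, for some $S\in\mathcal S$, the components with neighborhood $S$ have more than $\lambda|S|$ nodes in total. Take such components until their union $U$ first has more than $\lambda|S|$ nodes. Then $U$ is a pocket disjoint from $Z$, and $|U\cup N(U)|\le(\lambda+1)\Delta s+s\le C$. ∎

## 5. Proof of Theorem 1

We may assume that $n$ exceeds any desired constant, since smaller instances can be solved exactly. Write $E_\theta=\{e\in E:c_e\le\theta\}$, where $\theta$ ranges over the edge costs. Put
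$$b=\log(16CD),\qquad \kappa=Cb .$$

### Two lists

The list $\mathcal M$ contains, for each $\theta$, a model in $E_\theta$ with the fewest edges, provided there is one with at most $C\log n$ edges.

This list can be computed in polynomial time. A model consists of $t$ trees and $\binom t2$ further edges. So models of this size have polynomially many isomorphism types, which can be enumerated, and they have bounded treewidth. By color-coding [1], a copy of an $h$-node graph of treewidth $w$ can be found deterministically in time $2^{O(h)}n^{O(w)}$.

The second list is used to guess edges of an optimal solution.

**Lemma 6.** In polynomial time we can list a family $\mathcal P$ of edge sets, including all single edges, with the following property. For every $\theta$ and every $Q\subseteq E_\theta$ with $|Q|\ge n^{1/3}$, some $P\in\mathcal P$ satisfies
$$P\subseteq Q,\qquad |P|\ge\frac{\kappa\log n}{\log(2|E_\theta|/|Q|)}.$$

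*Proof.* Consider each $\theta$ and each integer $g$ with $n^{1/3}\le g\le|E_\theta|$. Put $R=2|E_\theta|/g\ge2$ and $p=\lceil\kappa\log n/\log R\rceil$. For large $n$ we have $p\le g$.

Partition $E_\theta$ into $\lfloor g/p\rfloor$ nearly equal blocks. Each has at most $2Rp$ edges. List all $p$-subsets of each block. A block contributes at most
$$(2eR)^p\le R^{4p}\le n^{4\kappa}R^4$$
sets, which is polynomial in $n$. Any $g$-subset of $E_\theta$ has at least $p$ edges in some block. ∎

### The algorithm

Return the cheapest $k$-connected graph $F\cup J$ among the following candidates.

1. Consider each set $U$ of at most $C$ nodes, each set $F$ of at most $C^2$ edges at $U$, and each $v\in U$. Obtain $G'$ from $G$ by deleting the edges at $U$ that are not in $F$. If $G'$ is $k$-connected, apply Lemma 1(b).
2. For each $M\in\mathcal M$ and $P\in\mathcal P$, apply Lemma 1(a) with $G'=G$ and $F=M\cup P$.

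For fixed $k$ this takes polynomial time.

### Analysis

Let $G^*$ be an optimal solution. It has at least $n$ edges. Order them by cost, $a_1\ge a_2\ge\cdots$.

Let $q$ be the power of two with $n/(4C)<q\le n/(2C)$. Apply Lemma 5 to $G^*$ minus its first $q$ edges, with $Z$ the set of ends of those edges.

**Case 1: there is a pocket $U$.** Since $U\cap Z=\emptyset$, it is also a pocket of $G^*$, with the same neighborhood. Let $F$ be the set of edges of $G^*$ at $U$, and let $v$ be the node that Lemma 3 gives for $G^*$ and $U$.

The algorithm tries this triple, and for it $G^*\subseteq G'$. By Lemmas 1(b) and 3, the resulting candidate is $k$-connected. Its cost is at most
$$c(F)+2(\mathrm{opt}-c(F))\le2\,\mathrm{opt}.$$

**Case 2: there is a model.** All its edges cost at most $a_q$. So some $M_0\in\mathcal M$ has
$$c(M_0)\le Ca_q\log n. \tag{1}$$
It suffices to find $M\in\mathcal M$ and $P\in\mathcal P$ with
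$$P\subseteq E(G^*),\qquad c(M)\le c(P). \tag{2}$$
Indeed, the corresponding candidate then costs at most
$$c(M)+c(P)+2(\mathrm{opt}-c(P))\le2\,\mathrm{opt}.$$

Put $h=\lfloor\frac12\log n\rfloor$ and $\theta_i=a_{q/2^i}$ for $0\le i\le h$. For large $n$ we have $q/2^h\ge n^{1/3}$ and $2^h\ge C\log n$.

If $\theta_{i+1}>2\theta_i$ for all $i<h$, then $a_1\ge2^h\theta_0\ge c(M_0)$. So (2) holds with $M=M_0$ and with $P$ consisting of the first edge of $G^*$.

Otherwise let $i<h$ be the first index with $\theta_{i+1}\le2\theta_i$. Then $\theta_i\ge2^i\theta_0$. Put $\theta=\theta_{i+1}$ and $d=|E_\theta|/n$.

Let $Q$ consist of the edges of $G^*$ in positions $q/2^{i+1}+1,\dots,q/2^i$. Their costs lie in $[\theta_i,\theta]$, and $|Q|=q/2^{i+1}\ge n^{1/3}$. Lemma 6 gives $P\in\mathcal P$ with $P\subseteq Q$ and
$$c(P)\ge\frac{\kappa\,\theta_i\log n}{\log R},\qquad\text{where }R=\frac{2|E_\theta|}{|Q|}\le16C\,2^id .$$

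If $E_\theta$ is sparse, this guess is large. If $E_\theta$ is dense, it contains a smaller model.

- Suppose $d<2^iD$. Then $\log R\le b+2i\le b2^i$. By (1),
$$c(P)\ge C\,2^{-i}\theta_i\log n\ge C\theta_0\log n\ge c(M_0).$$
- Suppose $d\ge2^iD$. Then $R\le16Cd^2$, so $\log R\le b\log d$. By Lemma 4, some $M\in\mathcal M$ has
$$c(M)\le 2\theta_i\cdot\frac{3t^3\log n}{\log d}\le\frac{C\theta_i\log n}{\log d}\le c(P).$$

So (2) holds in both situations. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

In this section all implied constants are absolute. We use two known results.

**Plotkin–Rao–Smith theorem** [23]. Given an $N$-node graph and integers $\ell,t\ge1$, one can find in polynomial time one of the following:

- a $K_t$ minor whose branch sets have diameter $O(\ell\log N)$;
- a set of $O(N/\ell+\ell t^2\log N)$ nodes whose removal leaves components with at most $2N/3$ nodes each.

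In the first case, pruning gives a model with $O(t^2\ell\log N)$ edges. In the second, grouping the components gives a separation with $|A|,|B|\le2N/3$.

**Mader's theorem** [20]. Call an edge of a $k$-connected graph *critical* if deleting it destroys $k$-connectivity. Every cycle of critical edges contains a node of degree exactly $k$.

**Lemma 7.** There is an integer $r=O(k^8\log^3n)$ with the following property. Let $G_0$ be a graph on $V$, with node weights $\mu\ge0$ satisfying $\mu(V)\le2\sqrt n$. In polynomial time we can find a model with at most $r$ edges, or a pocket $U$ with
$$|U\cup N(U)|\le r,\qquad\mu(U)\le4r/\sqrt n .$$

*Proof.* We use recursive separation, as in Frederickson's divisions [9]. Put
$$\delta=\frac1{8\lambda},\qquad h=\lceil\log_{4/3}n\rceil,\qquad \eta=\frac{\delta}{2h}.$$
Choose $\ell=\Theta(1/\eta)$ and $r=\Theta(k^2\eta^{-2}\log n)$ so that the following holds. On any subgraph with $N>r$ nodes, the Plotkin–Rao–Smith theorem gives a model with at most $r$ edges or a separator with at most $\eta N$ nodes.

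Start with the single piece $V$. While some piece $W$ has more than $r$ nodes, apply the theorem to $G_0[W]$. If it gives a model, stop. Otherwise replace $W$ by the two pieces $A\cup X$ and $B\cup X$.

Each new piece has at most $3|W|/4$ nodes, so the recursion has depth at most $h$. The final pieces $W_i$ therefore satisfy
$$\sum_i|W_i|\le(1+\eta)^hn\le(1+\delta)n .$$

Let $U_i$ be the set of nodes that lie only in $W_i$. Every edge lies within some piece, so $N(U_i)\subseteq W_i\setminus U_i$. A node in $j\ge2$ pieces contributes $j-1\ge j/2$ to $\sum_i|W_i|-n$. Hence
$$\sum_i|W_i\setminus U_i|\le2\delta n,\qquad \sum_i|U_i|\ge(1-\delta)n.$$
It follows that
$$\sum_i\Bigl(\lambda|N(U_i)|+\frac{\sqrt n}{4}\mu(U_i)\Bigr)\le\frac n4+\frac n2<\sum_i|U_i| .$$
So for some $i$ the term on the left is less than $|U_i|$. This set $U_i$ is the required pocket. ∎

### The algorithm

Put $\varepsilon=4r/\sqrt n$. If $\varepsilon>1/2$, use the algorithm of Belgi and Nutov [3]. Its solution costs at most $23\tau\le(2+42\varepsilon)\tau$. From now on assume $\varepsilon\le1/2$.

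Compute an optimal $x\in\mathrm{LP}(G)$. Call an edge *cheap* if $c_e\le\tau/\sqrt n$, and *expensive* otherwise. The expensive edges have total $x$-value at most $\sqrt n$. Let $\mu(u)$ be the total $x$-value of the expensive edges at $u$. Apply Lemma 7 to the graph of cheap edges.

**If we obtain a model $M$,** apply Lemma 1(a) with $G'=G$ and $F=M$. The total cost is at most $(2+\varepsilon/4)\tau$.

**If we obtain a pocket $U$,** let $G'$ be $G$ minus the expensive edges at $U$. The deleted edges have total $x$-value at most $\varepsilon$. On the edges of $G'$ put
$$x'_e=\min\{1,\ x_e/(1-\varepsilon)\}.$$

We check that $x'\in\mathrm{LP}(G')$. Consider a constraint with right-hand side $p$, and suppose exactly $j$ of its edges have $x'_e=1$. If $j\ge p$, it holds. Otherwise its other edges in $G'$ have total $x$-value at least
$$p-j-\varepsilon\ge(1-\varepsilon)(p-j),$$
and again it holds. In particular, $G'$ is $k$-connected. The set $U$ is a pocket of $G'$, with the same neighborhood as in the graph of cheap edges.

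For each $v\in U$, apply Lemma 1(b) to $G'$ with $F=\emptyset$. This gives an edge set $J_v$ with minimum degree at least $k$ and cost at most $2\tau/(1-\varepsilon)$.

Let $E_U$ be the set of edges of $G'$ at $U$. All of them are cheap. By Lemma 3, $J_v\cup E_U$ is $k$-connected for some $v\in U$. Find such a $v$ by testing. Then find an inclusion-minimal $I\subseteq E_U\setminus J_v$ such that $J_v\cup I$ is $k$-connected, and return $J_v\cup I$.

Every edge of $I$ is critical in $J_v\cup I$, and both its ends have degree greater than $k$. By Mader's theorem, $I$ is a forest on $U\cup N(U)$. So $|I|<r$, and
$$c(J_v\cup I)\le\frac{2\tau}{1-\varepsilon}+\frac{r\tau}{\sqrt n}\le(2+5\varepsilon)\tau .$$

### The lower bound

We pad the standard spanning-tree example. Take a cycle on $N=n-k+1\ge3$ nodes with unit edge costs. Add $k-1$ hubs, each joined to all other nodes at zero cost. A solution must stay connected when the hubs are deleted, so $\mathrm{opt}\ge N-1$.

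Give the cycle edges value $1/2$ and the zero-cost edges value 1. We check the constraint for a partition $(A,X,B)$.

If both $A$ and $B$ contain hubs, at least $|A|+|B|-1\ge k-|X|$ zero-cost edges join them.

Otherwise assume $B$ has no hub. Let $A$ contain $a$ hubs, and let $X$ contain $j$ cycle nodes. The right-hand side is $a+1-j$, and the zero-cost edges contribute $a|B|$. This suffices if $j\ge1$ or if $B$ is the whole cycle. In the remaining case, the cycle edges contribute at least 1 more.

Hence $\tau\le N/2$ and $\mathrm{opt}/\tau\ge2-2/N$. This proves Theorem 2. ∎
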